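# The cost of eliminating Skolem functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pudlák asked whether adding one Skolem function can give a superexponential speed-up over the predicate calculus. We show that the answer depends on equality. With equality, eliminating one unary Skolem function from a proof of size $L$ can require a tower of exponentials of height $\Omega(\sqrt L)$, even when arbitrary cuts are allowed, and this height is optimal. Without equality, any number of nested Skolem functions can be eliminated at elementary cost. The second result also answers a question of Baaz and Lolić on the $\varepsilon$-calculus.

## 1. Introduction

Suppose $\forall x\exists y\,\varphi(x,y)$ is logically valid and $f$ is a new function symbol. The axiom $\forall x\,\varphi(x,f(x))$ proves no new $f$-free sentences. Pudlák's Problem 22 in the list of Clote and Krajíček [7] asks whether it can shorten their proofs superexponentially, measured in symbols.

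### Previous results

- Cut elimination or the second $\varepsilon$-theorem removes $f$ at the cost of a tower of exponentials of unbounded height.
- Avigad [2] gave a polynomial elimination for theories that can code finite functions.
- Baaz, Hetzl and Weller [3] proved exponential upper and lower bounds for deskolemizing cut-free proofs.
- Komara [9] gave an elimination linear in the number of sequents, in a calculus without equality and with a restriction on how $f$ occurs in cuts. He records the general problem as open both with and without equality.
- Aguilera and Baaz [1] and Baaz and Lolić [4] obtained non-elementary speed-ups over *cut-free* LK. The latter paper asks whether $\varepsilon$-calculus derivations have an elementary translation into LK with cuts.

To my knowledge, no superpolynomial lower bound and no elementary upper bound was known for unrestricted proofs.

### New results

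Put $2_0(x)=x$, $2_{k+1}(x)=2^{2_k(x)}$ and $t_k=2_k(0)$. Let $\mathrm{LK}_=$ and $\mathrm{LK}$ be the sequent calculi with cut, with and without equality.

**Theorem 1.** Let $\varphi(x,y)$ be $\exists z\,F(x,z)\to F(x,y)$. There are valid sentences $\sigma_n$ in a fixed finite relational signature such that:

(a) $\forall x\,\varphi(x,f(x))\Rightarrow\sigma_n$ has an $\mathrm{LK}_=$ proof of size $O(n^2)$;

(b) for $n\ge6$, every $\mathrm{LK}_=$ proof of $\sigma_n$ has size at least $t_{n-1}/8$.

**Theorem 2.** Fix an $f$-free formula $\varphi(x,y)$ with $\forall x\exists y\,\varphi$ valid. If $\sigma$ is an $f$-free sentence and $\forall x\,\varphi(x,f(x))\Rightarrow\sigma$ has an $\mathrm{LK}_=$ proof of size $L$, then $\sigma$ has an $f$-free $\mathrm{LK}_=$ proof of size at most $t_{O(\sqrt L)}$.

So with equality the worst-case cost is $t_{\Theta(\sqrt L)}$.

**Theorem 3.** There is an absolute constant $c$ with the following property. Let $\Sigma$ be any signature without equality and let $f_1,\dots,f_m$ be new function symbols. Let $A_i(\bar x,y)$ be a formula over $\Sigma\cup\{f_1,\dots,f_{i-1}\}$, and let $\mathrm{Sk}_i$ be the sentence
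$$\forall\bar x\,\big(\exists y\,A_i(\bar x,y)\to A_i(\bar x,f_i(\bar x))\big).$$
If $\sigma$ is a $\Sigma$-sentence and $\mathrm{Sk}_1,\dots,\mathrm{Sk}_m\Rightarrow\sigma$ has an LK proof of size $L$, then $\sigma$ has an LK proof without the $f_i$ of size at most $2_c(L)$.

In Pudlák's setting, $\forall x\,\varphi(x,f(x))$ follows from such an axiom by a fixed proof. So without equality no non-elementary speed-up exists. Whether a polynomial bound holds in that case remains open.

### Method

Our method resembles the model-repair argument of Murali, Peña, Jhala and Madhusudan [12], who study the unfolding of recursive definitions in program verifiers. They observe that unfolding inspects only a closed set of function applications. Outside that set a model can be repaired, one stratum of definitions at a time, and a failed proof is explained by the resulting "rogue" model.

Our arguments are quantitative. For Theorem 1 we use structures that violate one axiom at one place, and repair them by moving the defect away from whatever the current line of a proof inspects. For Theorems 2 and 3 we carry out the repair of finite function tables inside the proof. In Theorem 3, stratification keeps those tables finite.

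Other ingredients are classical:

- The short proofs use Gentzen–Solovay shortening of cuts in Orevkov's relational form, and the Ferrante–Rackoff abbreviation trick (see [14]).
- The lower bound uses twisted double covers, in the tradition of Tseitin and of Cai, Fürer and Immerman [6], and Ehrenfeucht–Fraïssé locality. Otto [13] showed the related fact that choice adds expressive power over finite structures.
- Lemma 9 is a syntactic relative of Winkler's generic Skolem expansions [15].

## 2. Conventions

Formulas are built from atoms and $\bot$ by $\neg,\vee,\exists$, and are identified up to renaming of bound variables. Other connectives are abbreviations. A sequent is a pair of finite sets of formulas.

LK has initial sequents $A\Rightarrow A$ and $\bot\Rightarrow$, weakening, cut, and the usual left and right rules. $\mathrm{LK}_=$ adds the initial sequents $\Rightarrow t=t$ and $s=t,A(s)\Rightarrow A(t)$ for atomic $A$. As usual these apply to the whole language, including $f$.

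A proof is a sequence of sequents, so lines may be reused. Its *size* is its number of symbols, a variable counting as one. For any polynomially equivalent calculus, the results hold with $L^{\Theta(1)}$ in place of $\sqrt L$.

The *depth* of a formula is the height of its syntax tree, terms included. *Logical depth* ignores terms. A proof has *width at most $w$* if every formula has depth at most $w$ and every sequent has at most $w$ free variables. Width is at most size.

## 3. The sentences and their short proofs

The signature has unary $Z,B,C$, binary $S,<,\in,E,F,P,G,H$, and ternary $R$. The intended meanings are as follows.

- $Z$ and $S$ are zero and successor, and $R(y,x,z)$ means $y+2^x=z$.
- The numbers are the vertices of a reflexive graph $E$, with boundary $B$.
- $F(u,a)$ says that $a$ is one of a pair of "socks" over the vertex $u$.
- $P$ matches socks over adjacent vertices, and $C$ colours socks over the boundary.
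- The matching preserves colour along $G$-edges and reverses it along $H$-edges.

Let Ax be the conjunction of the universal closures of the following formulas.

1. $\exists x\,Z(x)$; $\ \exists x\,\neg Z(x)$; $\ Z(x)\to\neg\,u<x$.
2. $S(m,m')\to\neg\,m<m\ \wedge\ \forall u\,(u<m'\to u<m\vee u=m)$.
3. $Z(x)\wedge R(y,x,z)\to S(y,z)$; $\ S(x,x')\wedge R(y,x',z)\to\exists y'\,(R(y,x,y')\wedge R(y',x,z))$.
4. $S(m,m')\to\exists Y\forall u\,(u\in Y\leftrightarrow u\in X\vee u=m)\ \wedge\ \exists Y\forall u\,(u\in Y\leftrightarrow u\in X\wedge u\ne m)$.
5. $E(u,v)\to E(v,u)\wedge E(u,u)\wedge\exists a\,F(u,a)$.
6. $G(u,v)\vee H(u,v)\to E(u,v)\wedge B(u)\wedge B(v)$.
7. $(\exists u<m)E(u,m)\to(\exists p<m)\big(E(p,m)\wedge(\forall u<m)(E(u,m)\to E(u,p))\big)$.
8. $B(m)\wedge(\exists u<m)E(u,m)\to(\exists u<m)G(u,m)$.
9. $\bigwedge_{1\le i<j\le3}E(u_i,u_j)\wedge\bigwedge_{i=1}^3F(u_i,a_i)\to\big(P(a_1,a_3)\leftrightarrow(P(a_1,a_2)\leftrightarrow P(a_2,a_3))\big)$.
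10. $G(u,v)\wedge F(u,a)\wedge F(v,b)\to\big(P(a,b)\leftrightarrow(C(a)\leftrightarrow C(b))\big)$.
11. $H(u,v)\wedge F(u,a)\wedge F(v,b)\to\neg\big(P(a,b)\leftrightarrow(C(a)\leftrightarrow C(b))\big)$.

Here $X$ and $Y$ are ordinary first-order variables. For a formula $T(x)$, put
$$T'(z):=\exists x\exists y\,(T(x)\wedge Z(y)\wedge R(y,x,z)),$$
$$\mathrm{Bad}(T):=\exists z\exists u\exists v\,(T(z)\wedge u<z\wedge v<z\wedge H(u,v)).$$
Let $T_0=Z$ and $T_{k+1}=T_k'$, so that $T_k(z)$ is intended to mean $z=t_k$. Define
$$\sigma_n:=\mathrm{Ax}\to\neg\mathrm{Bad}(T_n).$$

Write Sk for $\forall x\,\varphi(x,fx)$. Since $f$ picks a sock over each vertex, a set of vertices can describe any other choice of socks. Let $I(m)$ say that there is an $X$ such that, for all $u,v<m$,
$$E(u,v)\to\big(P(fu,fv)\leftrightarrow(u\in X\leftrightarrow v\in X)\big),\tag{I1}$$
$$B(v)\to\big(C(fv)\leftrightarrow v\in X\big).\tag{I2}$$
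Call a formula *inductive* if it holds on $Z$ and is preserved along $S$.

**Lemma 4.** Ax and Sk imply that $I$ is inductive. They also imply that if $I(z)$ and $u,v<z$, then $\neg H(u,v)$.

*Proof.* By axiom 5 and Sk, $F(u,fu)$ holds whenever $u$ has a neighbour. Axiom 9 with repeated vertices then gives $P(fu,fu)$ and $P(fu,fv)\leftrightarrow P(fv,fu)$ whenever $E(u,v)$.

$I$ holds on $Z$ by axiom 1. Suppose $X$ witnesses $I(m)$ and $S(m,m')$. By axiom 4 we can take $Y$ to agree with $X$ away from $m$, and decide freely whether $m\in Y$. By axiom 2 and the previous paragraph, it suffices to check (I1) for pairs $(u,m)$ with $u<m$, and (I2) at $m$.

If $m$ has no smaller neighbour, put $m\in Y$ iff $C(fm)$.

Otherwise take $p$ from axiom 7, and put $m\in Y$ iff $(p\in X\leftrightarrow P(fp,fm))$. For a neighbour $u<m$ of $m$, axiom 9 for $u,p,m$ and (I1) for $u,p$ give (I1) for $u,m$. If $B(m)$, take $u<m$ with $G(u,m)$ by axiom 8. Then axioms 6 and 10, (I1) for $u,m$, and (I2) at $u$ give (I2) at $m$.

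The last assertion follows from (I1), (I2) and axioms 6 and 11. ∎

**Proof of Theorem 1(a).** For a formula $A(x)$, put
$$JA(x):=\forall y\forall z\,(R(y,x,z)\wedge A(y)\to A(z)).$$
By axiom 3, if $A$ is inductive then so is $JA$. We need to iterate $J$ without doubling the formula each time.

For a binary predicate $Q$, let $Q^+(x):=\exists b\,(Z(b)\wedge Q(x,b))$. Let $\mathrm{Good}(Q)$ say that $Q^+$ is inductive, that $Q^+$ respects $=$, and that
$$\forall x\forall b\,\big(Q(x,b)\leftrightarrow(Q^+(x)\leftrightarrow Z(b))\big).$$
Define $Q'(x,b)$ by the following formula, in which $Q$ occurs once:
$$\begin{aligned}\exists y_1y_2\,\forall y_3y_4\,\exists b_1b_2b_3b_4\,\big[\ &\forall y\forall c\,\big(\textstyle\bigvee_i(y=y_i\wedge c=b_i)\to Q(y,c)\big)\\ \wedge\ &\big(\neg Z(b)\to R(y_1,x,y_2)\wedge Z(b_1)\wedge\neg Z(b_2)\big)\\ \wedge\ &\big(Z(b)\wedge R(y_3,x,y_4)\wedge Z(b_3)\to Z(b_4)\big)\big].\end{aligned}$$
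Under $\mathrm{Good}(Q)$, the first conjunct says that $Z(b_i)\leftrightarrow Q^+(y_i)$ for each $i$. Such $b_i$ exist by axiom 1. Hence $Q'(x,b)$ is equivalent to $JQ^+(x)\leftrightarrow Z(b)$, and $Q'^+$ is equivalent to $JQ^+$.

Let $Q_0(x,b):=(I(x)\leftrightarrow Z(b))$ and $Q_{k+1}:=Q_k'$. Write $T\subseteq A$ for $\forall x\,(T(x)\to A(x))$. By Lemma 4 and the above, the following five sequents are valid, where $Q$ and $T$ are predicate letters:

- $\mathrm{Ax},\mathrm{Sk}\Rightarrow\mathrm{Good}(Q_0)$;
- $\mathrm{Ax},\mathrm{Good}(Q)\Rightarrow\mathrm{Good}(Q')$;
- $\mathrm{Good}(Q)\Rightarrow Z\subseteq Q^+$;
- $\mathrm{Ax},\mathrm{Good}(Q),T\subseteq Q'^+\Rightarrow T'\subseteq Q^+$;
- $\mathrm{Ax},\mathrm{Sk},T\subseteq Q_0^+\Rightarrow\neg\mathrm{Bad}(T)$.

Their validity needs no equality axioms for $Q$ or $T$. By completeness, fix proofs that use none. Formulas can then be substituted for $Q$ and $T$ in these proofs.

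Using such instances, derive $\mathrm{Good}(Q_k)$ for $k\le n$, then $T_j\subseteq Q_{n-j}^+$ for $j=0,\dots,n$, and finally $\neg\mathrm{Bad}(T_n)$. There are $O(n)$ instances, each of size $O(n)$. Every structure has an expansion satisfying Sk, so $\sigma_n$ is valid. ∎

## 4. The lower bound

Fix $n\ge6$ and put $w=t_{n-1}/8-1$. Suppose $\sigma_n$ has a proof of size at most $w$. Remove any symbols outside the signature by replacing all non-variable terms with one fresh variable, and all atoms of other relations with $\bot$. This leaves a relational proof of width at most $w$, from which we derive a contradiction.

Put $D=4^w$, $g=16^w$ and $h=8g$. Then
$$g>(w+1)(2D+1),\qquad (h+1)(2h+1)\le2^{8w+8}=t_n.$$

### 4.1 Structures with one defect

Identify the number $x+(2h+1)y$, where $0\le x\le2h$, with the vertex $(x,y)$ in column $x$ and row $y$. Distances are taken in the maximum norm. The universe is the disjoint union of $\mathbb N$ and the set of socks $\mathbb N\times\mathbb Z_2$. The relations other than $P$ are as follows.

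- $Z,S,<,R$ have their intended meanings on $\mathbb N$, and $u\in X$ means that bit $u$ of the number $X$ is 1.
- $E(u,v)$ means that $u,v$ are vertices at distance at most 1.
- $F(u,a)$ means that $a$ is $(u,0)$ or $(u,1)$.
- $B$ is the triangle consisting of row 0 and the vertices $(j,j)$ and $(2h-j,j)$ for $0\le j\le h$.
- $C$ holds of the socks $(u,0)$ with $u\in B$.
- $H$ is the single undirected edge between $(h,h)$ and $(h+1,h-1)$. $G$ consists of all other $E$-pairs in $B$.

Call this structure $M$. It satisfies axioms 1–8. For axiom 7, take $p=(x,y-1)$ when $m=(x,y)$ with $y>0$, and $p=(x-1,0)$ when $y=0$. For axiom 8, take the preceding vertex on the same side of the triangle, using the left side at the apex. Also $M\models\mathrm{Bad}(T_n)$, because every vertex of $B$ is less than $t_n$.

Let $2g\le d\le3g$. For adjacent $u,v$, put $c_d(u,v)=1$ if $\{u,v\}=\{(h,y),(h+1,y')\}$ with $y\ge d$. Put $c_d(u,v)=0$ otherwise. Expand $M$ to $M_d$ by
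$$P((u,i),(v,j))\iff E(u,v)\text{ and }i+j=c_d(u,v)\text{ in }\mathbb Z_2.$$
The only edge inside $B$ with $c_d=1$ is the $H$-edge, so $M_d$ satisfies axioms 10 and 11.

Let $\chi$ be the indicator function of the columns $x>h$. We use the following observation twice.

(†) On edges wholly below row $d$ we have $c_d=0$. On edges wholly above it, $c_d(u,v)=\chi(u)+\chi(v)$.

Three pairwise adjacent vertices that avoid row $d$ lie on one side of it, so $c_d$ sums to zero around them. Thus axiom 9 can fail only when one of its socks lies over row $d$.

### 4.2 States and repair

A *state* is a pair $s=(d,\alpha)$, where $2g\le d\le3g$ and $\alpha$ is an assignment to finitely many variables. We require every sock in the range of $\alpha$ to lie over a vertex at distance more than $D$ from row $d$.

The *support* of $s$ consists of $B$ and the vertices under these socks. Let $N_r(s)$ be the set of vertices within distance $r$ of the support. Write $s|V$ for the restriction of $s$ to the variables $V$.

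A function $\gamma:\mathbb N\to\mathbb Z_2$ that vanishes on $B$ acts on $M$ by fixing numbers and sending $(u,i)$ to $(u,i+\gamma(u))$. This is an automorphism of $M$. For states $s=(d,\alpha)$ and $s'=(d',\alpha')$, write $s\approx_r s'$ if some such $\gamma$ satisfies $\alpha'=\gamma\circ\alpha$ and
$$c_d(u,v)+c_{d'}(u,v)=\gamma(u)+\gamma(v)\quad\text{for all adjacent }u,v\in N_r(s).\tag{$*$}$$
This is an equivalence relation. It is preserved by decreasing $r$ and by restricting both states.

**Lemma 5 (repair).** Let $s=(d,\alpha)$ have at most $w$ variables, and let $q$ be a vertex. There is a state $(d',\alpha')\approx_D s$ such that $q$ is at distance more than $D$ from row $d'$.

*Proof.* Since $g>(w+1)(2D+1)$, some row $d'\in[2g,3g]$ is at distance more than $D$ from $q$ and from the vertices under the socks of $\alpha$. Likewise, some column $e\in[h+1,h+g]$ is at distance more than $D$ from the vertices under those socks. Let $\gamma$ be the indicator function of the rectangle
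$$h<x\le e,\qquad\min(d,d')\le y<\max(d,d'),$$
and put $\alpha'=\gamma\circ\alpha$.

Both sides of $(*)$ vanish unless the edge lies in the box $[h,h+g+1]\times[2g-1,3g+1]$. This box is at distance at least $2g-1>D$ from $B$. So if an edge of $N_D(s)$ lies in the box, its ends are within distance $D$ of vertices under socks of $\alpha$. They therefore avoid rows $d,d'$ and column $e$, and lie on the same side of each of these three lines.

If the ends lie between the two rows and left of column $e$, each side of $(*)$ equals 1 exactly when the edge joins columns $h$ and $h+1$. Otherwise both sides are 0. ∎

**Lemma 6 (amalgamation).** Let $1\le r\le D/4$. Let $s$ be a state with domain $W$, where $|W|\le w$, and let $V\subseteq W$ and $x\notin W$. Suppose the state $s_1$ has domain $V\cup\{x\}$ and $s_1|V\approx_{4r}s|V$. Then some state $s_2$ with domain $W\cup\{x\}$ satisfies
$$s_2|W\approx_D s\qquad\text{and}\qquad s_2|(V\cup\{x\})\approx_r s_1.$$

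*Proof.* Let $b=s_1(x)$. If $b$ is a number, take $s_2=s[x\mapsto b]$.

Otherwise $b$ lies over a vertex $q$. By Lemma 5 we may replace $s$ by a $\approx_D$-equivalent state whose defect row is at distance more than $D$ from $q$. Let $\gamma$ witness $s_1|V\approx_{4r}s|V$, and let $U$ be the ball of radius $r$ about $q$.

If $q\in N_{3r}(s|V)$, then $U\subseteq N_{4r}(s|V)$, and $s_2=s[x\mapsto\gamma b]$ works.

Otherwise $U$ is disjoint from $N_r(s|V)$, and no edge joins the two sets. The ball $U$ misses both defect rows. By (†), we can redefine $\gamma$ on $U$ as either $0$ or $\chi$ so that $(*)$ holds on $U$. With this $\gamma$, take $s_2=s[x\mapsto\gamma b]$. ∎

### 4.3 A truth definition that avoids the defect

Let $\rho(A)$ denote quantifier rank. For $\rho(A)\le w$, and a state $s=(d,\alpha)$ that assigns the free variables of $A$, define $s\Vdash A$ by recursion.

- For atoms and $\bot$, use truth in $M_d$ under $\alpha$.
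- Treat $\neg$ and $\vee$ classically.
- Let $V$ be the set of free variables of $\exists xA$, and let $r=4^{\rho(A)}$. Then $s\Vdash\exists xA$ iff some state $s_1$ with domain $V\cup\{x\}$ satisfies $s_1|V\approx_{4r}s|V$ and $s_1\Vdash A$.

**Lemma 7.**

(a) Whether $s\Vdash A$ depends only on the $\approx_{4^{\rho(A)}}$-class of the restriction of $s$ to the free variables of $A$.

(b) For a substitution $\tau$ of variables for variables, $(d,\alpha)\Vdash A\tau$ iff $(d,\alpha\circ\tau)\Vdash A$.

(c) A sentence without $P$, of rank at most $w$, is forced iff it is true in $M$.

*Proof.* Each part is an induction on formulas.

(a) The map $\gamma$ preserves $P$-atoms by $(*)$. It preserves other atoms because it is an automorphism of $M$. The quantifier case is transitivity of $\approx$.

(b) The definitions of state and support depend only on $d$ and the range of the assignment. So, after restricting to the relevant free variables, the states equivalent to $(d,\alpha\circ\tau)$ are exactly the $(d',\alpha'\circ\tau)$ with $(d',\alpha')$ equivalent to $(d,\alpha)$. This gives the quantifier case, and the others are immediate.

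(c) We show that forcing agrees with truth on all subformulas. Each has at most $w$ free variables. If $\exists xA$ is forced, it is true under an automorphic image of the assignment, and hence true. Conversely, suppose it has a witness $b$ in $M$, and restrict $\alpha$ to its free variables. If $b$ is a number, use it directly. If $b$ is a sock, apply Lemma 5 to the vertex under $b$, and use the state $(d',\gamma\circ\alpha[x\mapsto b])$. ∎

A state *refutes* a sequent if it forces every formula on the left and none on the right.

**Lemma 8.** No state refutes a line of a proof of width at most $w$.

*Proof.* Initial sequents are not refuted. For the equality axioms, this is because they consist of atoms and hold in every $M_d$.

Suppose $s$ refutes the conclusion of an inference. By Lemma 7(a), we may assume that its domain is the set of free variables of that conclusion. We find a state refuting a premise.

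For every rule except $\exists$-left, assign the number 0 to any additional variables. Weakening, cut and the propositional rules are then immediate. For $\exists$-right, Lemma 7(b) shows that $s\Vdash A[y/x]$ implies $s\Vdash\exists xA$.

For $\exists$-left, let $x$ be the eigenvariable and let $s_1$ witness $s\Vdash\exists xA$. Apply Lemma 6 with $r=4^{\rho(A)}$. By Lemma 7(a), the resulting state $s_2$ forces $A$ and agrees with $s$ on all formulas of the conclusion. So it refutes the premise. ∎

**Proof of Theorem 1(b).** Since $\sigma_n$ occurs in the proof, its rank is at most $w$. By Lemma 7(c), axioms 1–8 and $\mathrm{Bad}(T_n)$ are forced. The quantifier-free formulas 9–11 hold at every state by §4.1, so their universal closures are forced too. Thus $(2g,\emptyset)$ refutes $\Rightarrow\sigma_n$, contradicting Lemma 8. ∎

**Remark.** The same proof works if $M$ is expanded by arbitrary relations on $\mathbb N$, and all true $P$-free sentences are allowed as axioms. So Avigad's coding hypothesis cannot be replaced by the assumption that the theory contains true arithmetic on a definable part of its universe.

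## 5. The matching upper bound

We use the standard bound for cut elimination. An LK proof of size $s$ whose cut formulas have logical depth at most $k$ can be turned into a cut-free tree proof of size at most $2_{O(k+1)}(s)$. See [5; 14, §5], and [11] for the size of terms. The square root below comes from a depth argument of the kind used in [10, 14].

**Proof of Theorem 2.** Write Sk for $\forall x\,\varphi(x,fx)$.

*Step 1: reduce the depth.* Let $\lambda(A)$ count the connectives and quantifiers in $A$. Let $\Lambda$ be the set of values of $\lambda$ on principal formulas of logical inferences in the given proof. Then $1+2+\dots+|\Lambda|\le L$, so $|\Lambda|\le\sqrt{2L}$.

Write each formula $A$ as $\mu(\bar t)$. Here $\bar t$ lists the maximal term occurrences containing no variable bound in $A$, and the pattern $\mu$ has distinct canonical variables in their places. Define $A^*$ as follows.

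- Atoms and $\bot$ are unchanged.
- If $\lambda(A)\in\Lambda$, then $*$ commutes with the outermost symbol of $A$.
- Otherwise $A^*=P_\mu(\bar t)$, for a new predicate $P_\mu$.

This operation preserves free variables and commutes with substitution. It therefore maps the proof to a proof, in which all formulas have logical depth at most $|\Lambda|$.

*Step 2: eliminate cuts.* Let Eq consist of the universal closures of the equality axioms used. Move Eq into the antecedent, eliminate cuts, and substitute $\mu$ back for $P_\mu$. Expand identity axioms to atomic ones. We obtain a cut-free proof of $\mathrm{Eq},\mathrm{Sk}\Rightarrow\sigma$ of size $2_{O(\sqrt L)}(L)$.

Delete all ancestors of Eq and Sk that still contain one of their outer quantifiers. An inference introducing the innermost such quantifier is simulated by a cut against an equality axiom or an instance $\varphi(s,fs)$. The result is an $\mathrm{LK}_=$ derivation of $\sigma$ from initial sequents $\Rightarrow\varphi(s,fs)$. By the subformula property, no term beginning with $f$ contains a bound variable.

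*Step 3: remove $f$.* Replace each maximal $f$-term $fs$ by a new variable $v_{fs}$, and denote this operation by $\circ$. For a finite set $\mathcal T$ of $f$-terms closed under $f$-subterms, let $\mathrm{Tab}(\mathcal T)$ consist of the formulas
$$\varphi(s^\circ,v_{fs}),\qquad s^\circ=s'^\circ\to v_{fs}=v_{fs'}\qquad(fs,fs'\in\mathcal T).$$
For each line $\Gamma\Rightarrow\Delta$, with $\mathcal T$ the set of all its $f$-terms, we derive $\mathrm{Tab}(\mathcal T),\Gamma^\circ\Rightarrow\Delta^\circ$.

Initial sequents follow from Tab. Logical rules are preserved, because no $f$-term contains a bound variable. In particular, the premise and conclusion of $\exists$-left have the same $f$-terms, so the eigenvariable does not occur in Tab.

It remains to discharge hypotheses about terms that occur in a premise but not in the conclusion. Remove these terms longest first. A suitable value of $v_{fs}$ provably exists: take $v_{fs'}$ if $s^\circ=s'^\circ$ for some remaining term $fs'$, and otherwise use $\forall x\exists y\,\varphi$.

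Step 3 has polynomial cost, and the last line has $\mathcal T=\emptyset$. The total size is $2_{O(\sqrt L)}(L)\le t_{O(\sqrt L)}$. ∎

## 6. Elementary elimination without equality

Without equality, a Skolem function may choose differently on different copies of the same element. We exploit this by defining it on a new sort that covers the old one.

The intermediate proofs are in many-sorted $\mathrm{LK}_=$. Write $\Theta\vdash_w\sigma$ if $\sigma$ has a proof of width at most $w$ with the sentences of $\Theta$ as axioms. We track only width until the final step.

### 6.1 Removing one covering sort

Let $\Theta$ be a theory and $s$ one of its sorts. A *cover extension* $\Theta'$ adds a sort $s'$, a function $\pi:s'\to s$, some functions $g:(s')^r\to s$, and the axioms
$$\forall y\exists x\,(\pi x=y),\qquad\forall\bar x\,\big(\exists y\,\theta_g(\pi\bar x,y)\to\theta_g(\pi\bar x,g\bar x)\big).$$
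Each $\theta_g(\bar u,y)$ is a formula in the language of $\Theta$. Note that the only terms of sort $s'$ are variables.

**Lemma 9.** Let $w\ge L\ge2$. Suppose there are at most $L$ functions $g$, each of arity at most $L$, and each $\theta_g$ has depth at most $w$. If $\sigma$ is a sentence in the language of $\Theta$ and $\Theta'\vdash_w\sigma$, then $\Theta\vdash_{w^{O(L)}}\sigma$.

*Proof.* For a list $V$ of distinct variables of sort $s'$, introduce variables of sort $s$: one variable $v_a$ for each $a\in V$, and one variable $v_{g,\bar a}$ for each $g$ and each tuple $\bar a$ from $V$. Call this set $\mathrm{var}(V)$. Let $\mathrm{Tab}(V)$ be the conjunction of all formulas
$$\exists y\,\theta_g(v_{a_1},\dots,v_{a_r},y)\to\theta_g(v_{a_1},\dots,v_{a_r},v_{g,\bar a}).$$
Each conjunct has its own variable $v_{g,\bar a}$, which occurs in no other conjunct, and a value satisfying it provably exists. This gives the *repair rule*: a conjunct can be discharged from an antecedent whenever its own variable occurs nowhere else in the sequent.

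For a formula $A$ whose free $s'$-variables are in $V$, define $A^V$ by treating distinct members of $V$ as distinct elements.

- Replace $\pi a$ by $v_a$, and $g\bar a$ by $v_{g,\bar a}$.
- Replace an equation $a=b$ of sort $s'$ by $\neg\bot$ if $a$ and $b$ are the same variable, and by $\bot$ otherwise.
- Commute with connectives and with quantifiers over old sorts.
- For $x$ of sort $s'$, put
$$(\exists x\,A(x))^V:=\bigvee_{a\in V}A(a)^V\ \vee\ \exists\bar v\,\big(\mathrm{Tab}(Vb)\wedge A(b)^{Vb}\big),$$
where $b$ is fresh, $Vb$ is $V$ followed by $b$, and $\bar v$ lists $\mathrm{var}(Vb)\setminus\mathrm{var}(V)$.

This translation commutes with substitution for variables of old sorts.

*Claim 1. If every member of $V$ is in $W$, then $\mathrm{Tab}(W)$ proves $A^V\leftrightarrow A^W$.*

Use induction on $A$, for all $V$ and $W$ at once. Only the quantifier over $s'$ needs an argument. Take $b\notin W$. The disjuncts for $a\in V$ correspond by induction.

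From left to right, assume $\mathrm{Tab}(Vb)\wedge A(b)^{Vb}$. The conjuncts of $\mathrm{Tab}(Wb)$ missing from both $\mathrm{Tab}(W)$ and $\mathrm{Tab}(Vb)$ have fresh variables of their own, so the repair rule lets us assume them. Induction gives $A(b)^{Wb}$, and hence the last disjunct on the right.

From right to left, first assume $A(a)^W$ with $a\in W\setminus V$. Induction gives $A(a)^{Va}$, and $\mathrm{Tab}(Va)$ follows from $\mathrm{Tab}(W)$. This witnesses the last disjunct on the left. Similarly, $\mathrm{Tab}(Wb)\wedge A(b)^{Wb}$ gives $\mathrm{Tab}(Vb)\wedge A(b)^{Vb}$. This proves Claim 1.

*Claim 2. Let $\Gamma\Rightarrow\Delta$ be a line of the given proof. Let $\alpha$ be any substitution of variables for its free $s'$-variables, and let $V$ list the range of $\alpha$. Then $\Theta$ proves*
$$\mathrm{Tab}(V),(\Gamma\alpha)^V\Rightarrow(\Delta\alpha)^V.$$

By Claim 1 and the repair rule, this sequent is interderivable with its version for any larger list. So in an induction on the proof we may extend $\alpha$ to the premises of an inference and use one list throughout.

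Weakening, cut, propositional rules and old-sort quantifier rules translate to themselves. The rule $\exists$-right for $s'$ introduces one of the disjuncts $A(a)^V$.

For $\exists$-left for $s'$, apply the induction hypothesis with the eigenvariable sent to each $a\in V$, and also to a fresh $b$. In the last case, use Claim 1 to return the side formulas from $Vb$ to $V$, and then quantify $\bar v$. Combine the cases by $\vee$-left.

Equality axioms of sort $s'$ become trivial. Those of old sorts become equality axioms or trivial sequents. Axioms of $\Theta$ are unchanged. The translation of surjectivity follows by taking $v_b=y$ and using the repair rule. Each case in the translation of the axiom for $g$ asserts a conjunct of the table assumed in that case. This proves Claim 2.

Apply Claim 2 to the last line and discharge $\mathrm{Tab}(\emptyset)$. We obtain $\sigma$.

Finally we bound the width. In Claim 1, the quantity $|W|+\rho(A)$ never increases along the induction, so all lists have length $O(w)$. Hence all sets $\mathrm{var}(W)$ have size at most some $u=w^{O(L)}$. The sequents used have $O(u+w)$ free variables, and their formulas have depth $O(w(u+w))$. ∎

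### 6.2 Proof of Theorem 3 for relational $\Sigma$

We may take $\Sigma$ to consist of the symbols in the proof other than the $f_i$. Put
$$\ell_i=iL,\qquad p=(m+1)L,\qquad q=p+L.$$
Use sorts $0,\dots,q$, with $\Sigma$ on sort 0. There are projections $\pi$ from sort $k+1$ to sort $k$. For $\ell_i\le k<q$ there is a copy $f_i^k$ of $f_i$, with arguments of sort $k+1$ and values of sort $k$.

Given sorts for its variables, the value $t[k]$ of a term at level $k$ is defined by
$$x[k]=\pi^{j-k}x\quad(x\text{ of sort }j\ge k),$$
$$f_i(\bar t)[k]=\pi^{l-k}f_i^l(\bar t[l+1])\quad(l=\max(k,\ell_i)).$$
Suppose $t$ uses only $f_1,\dots,f_i$, nested at most $L$ deep. Then this recursion calls only levels up to $\max(k,\ell_i)+L$.

Let $A^{(j)}$ result from giving all variables of $A$ sort $j$ and replacing each atom $R(\bar t)$ by $R(\bar t[0])$. Then $A^{(p)}$ is defined for every formula of the proof. Also $A_i^{(\ell_i)}$ is defined and uses only levels up to $\ell_i$.

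Start with the empty theory $\Theta_0$ on sort 0. Let $\Theta_{k+1}$ be the cover extension of $\Theta_k$ that adds sort $k+1$ and the functions $f_i^k$ with $\ell_i\le k$, where
$$\theta_{f_i^k}(\bar u,y):=\begin{cases}A_i^{(\ell_i)}(\bar u,y)&\text{if }k=\ell_i,\\ \pi y=f_i^{k-1}(\bar u)&\text{if }k>\ell_i.\end{cases}$$
By surjectivity, $\Theta_q$ proves $\pi f_i^k(\bar x)=f_i^{k-1}(\pi\bar x)$ for $k>\ell_i$. Induction on terms then gives
$$\pi(t[k+1])=t[k]\tag{1}$$
whenever both sides are defined.

Let $\widehat A$ be the translation in which bound variables have sort $p$, free variables have sort $q$, and atoms are again evaluated at level 0. For $j\le p$, whenever both sides are defined, $\Theta_q$ proves
$$\widehat{A(\bar t)}\leftrightarrow A^{(j)}(\bar t[j]).\tag{2}$$
This is an induction on $A$, allowing the terms $\bar t$ to contain variables of sort $p$ as well. Atoms use (1), and quantifiers use surjectivity of $\pi^{p-j}$.

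Now translate the given proof by $A\mapsto\widehat A$.

- An $\exists$-right inference with term $t$ uses the witness $t[p]$, by (2).
- An $\exists$-left inference uses surjectivity of $\pi^{q-p}$.
- $\widehat{\mathrm{Sk}_i}$ follows from the axiom for $f_i^{\ell_i}$ at the arguments $\bar x[\ell_i+1]$, by (2) with $j=\ell_i$.
- $\widehat\sigma$ implies $\sigma$, by (2) with $j=0$.

All these derivations have width polynomial in $L$. Apply Lemma 9 a total of $q=O(L^2)$ times. We obtain a one-sorted relational $\mathrm{LK}_=$ proof of $\sigma$ of width at most $2_2(L^{O(1)})$.

Next remove equality. Replace $x=y$ by the conjunction, over all relations $R$ of $\Sigma$ and all argument positions, of
$$\forall\bar z\,\forall\bar z'\,\big(R(\bar z,x,\bar z')\leftrightarrow R(\bar z,y,\bar z')\big).$$
The equality axioms become provable in LK, and the width remains at most some $w=2_2(L^{O(1)})$.

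Finally convert width to size. An inference involves at most $3w$ free variables. By induction on the proof, every injective renaming of a line into a fixed set of $3w$ variables is therefore derivable using only such renamed lines. There are at most $2_2(O(w))$ formulas of depth at most $w$ with these free variables, and hence at most $2_3(O(w))$ sequents. Deleting repeated lines gives a proof of size $2_{O(1)}(L)$. ∎

### 6.3 Proof of Theorem 3 for arbitrary $\Sigma$

Consider the $\Sigma$-atoms $a(z_1,\dots,z_k)$ with at most $L$ symbols in which $z_1,\dots,z_k$ occur once each, in that order. For each such atom introduce a relation symbol $P_a$, identifying $P_{R(\bar z)}$ with $R$.

For a function symbol $g$ of $\Sigma$, possibly a constant, let $\theta_g(\bar x,y)$ be the conjunction of the formulas
$$\forall\bar z\,\forall\bar z'\,\big(P_a(\bar z,y,\bar z')\leftrightarrow P_{a'}(\bar z,\bar x,\bar z')\big),$$
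over all pairs $a,a'$ such that $a'(\bar z,\bar x,\bar z')$ is $a(\bar z,g\bar x,\bar z')$. Put $\tau:=\bigwedge_g\forall\bar x\exists y\,\theta_g$.

Regard each $g$ as a Skolem function for $\theta_g$, placed before $f_1$. Its Skolem axiom and $\tau$ give $\theta_g(\bar x,g\bar x)$. Using these equivalences, absorb the function symbols of $\sigma$ into the indices $a$, outermost first. This proves $\sigma\leftrightarrow\sigma^\circ$ for a relational sentence $\sigma^\circ$.

Hence the relational sentence $\tau\to\sigma^\circ$ has a proof of size $2^{L^{O(1)}}$ from nested Skolem axioms. By §6.2 it has an LK proof of size $2_{O(1)}(L)$. In that proof substitute $a$ for each $P_a$. Then $\sigma^\circ$ becomes $\sigma$, and $\tau$ becomes provable by taking $y=g\bar x$. ∎

## 7. The $\varepsilon$-calculus

A proof in Hilbert's $\varepsilon$-calculus without equality [8] is a propositional derivation from critical formulas $A(t)\to A(\varepsilon_yA(y))$. The translation $\sigma^\varepsilon$ replaces each $\exists y\,A(y)$ by $A(\varepsilon_yA(y))$.

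**Corollary 10.** If $\sigma$ is a sentence without equality and $\sigma^\varepsilon$ has such a proof of size $L$, then $\sigma$ has an LK proof of size elementary in $L+|\sigma|$.

*Proof.* Write each $\varepsilon$-term as $e(\bar t)$, where $\bar t$ lists its maximal proper subterm occurrences that have no free occurrence of a variable bound by an enclosing $\varepsilon$ of the term. Here $e(\bar x)=\varepsilon_yA(\bar x,y)$ is the usual $\varepsilon$-matrix. Recursively replace $e(\bar t)$ by $f_e(\bar t)$ for a new symbol $f_e$. This translation commutes with substitution.

Regard $f_e$ as a Skolem function for the translation of $A$. That formula involves only matrices with fewer $\varepsilon$'s, so the Skolem axioms can be ordered as Theorem 3 requires. They imply the translated critical formulas. By induction on $\sigma$, they also imply that $\sigma$ is equivalent to the translation of $\sigma^\varepsilon$. These derivations have elementary size, so Theorem 3 applies. ∎

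The quantifier rules of the calculus in [4] are derivable from critical formulas. So Corollary 10 answers the question of Baaz and Lolić positively, with proofs measured in symbols.

If the equality axioms are extended to $\varepsilon$-terms, the answer changes. Putting $f(x)=\varepsilon_yF(x,y)$ in Theorem 1 shows that adding $\varepsilon$-terms and critical formulas to $\mathrm{LK}_=$ gives a non-elementary speed-up.

## References

1. J. P. Aguilera and M. Baaz, Unsound inferences make proofs shorter, *J. Symbolic Logic* 84 (2019), 102–122.
2. J. Avigad, Eliminating definitions and Skolem functions in first-order logic, *ACM Trans. Comput. Logic* 4 (2003); also LICS 2001, 139–146.
3. M. Baaz, S. Hetzl and D. Weller, On the complexity of proof deskolemization, *J. Symbolic Logic* 77 (2012), 669–686.
4. M. Baaz and A. Lolić, Epsilon calculus provides shorter cut-free proofs, arXiv:2401.09183.
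5. S. R. Buss, An introduction to proof theory, in *Handbook of Proof Theory*, Elsevier, 1998.
6. J.-Y. Cai, M. Fürer and N. Immerman, An optimal lower bound on the number of variables for graph identification, *Combinatorica* 12 (1992), 389–410.
7. P. Clote and J. Krajíček, Open problems, in *Arithmetic, Proof Theory, and Computational Complexity*, Oxford University Press, 1993.
8. D. Hilbert and P. Bernays, *Grundlagen der Mathematik II*, Springer, 1939.
9. J. Komara, Efficient elimination of Skolem functions in LKʰ, arXiv:1909.01697.
10. J. Krajíček, On the number of steps in proofs, *Ann. Pure Appl. Logic* 41 (1989), 153–178.
11. J. Krajíček and P. Pudlák, The number of proof lines and the size of proofs in first order logic, *Arch. Math. Logic* 27 (1988), 69–84.
12. A. Murali, L. Peña, R. Jhala and P. Madhusudan, Complete first-order reasoning for functional programs, arXiv:2605.23022.
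13. M. Otto, Epsilon-logic is more expressive than first-order logic over finite structures, *J. Symbolic Logic* 65 (2000).
14. P. Pudlák, The lengths of proofs, in *Handbook of Proof Theory*, Elsevier, 1998.
15. P. M. Winkler, Model-completeness and Skolem expansions, in *Model Theory and Algebra*, Lecture Notes in Mathematics 498, Springer, 1975.
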